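\documentclass[10pt]{amsart}
\usepackage[margin=1.25in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincor}[maintheorem]{Corollary}
\newtheorem{mainconj}[maintheorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\sN}{\mathcal N}
\newcommand{\sP}{\mathcal P}
\newcommand{\sS}{\mathcal S}
\newcommand{\sU}{\mathcal U}
\newcommand{\bM}{\mathbf M}
\newcommand{\bH}{\mathbf H}
\newcommand{\C}{\mathbb C}
\newcommand{\lt}{\triangleright}
\newcommand{\rt}{\triangleleft}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\HS}{\mathrm{HS}}

\begin{document}
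\title[A two-point theorem for amenable subalgebras]{A Two-Point Theorem for Amenable Subalgebras of Relatively Hyperbolic Group Factors and Some Applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be an ICC group that is hyperbolic, or hyperbolic relative to virtually nilpotent subgroups. We prove that $L(G)$ has the Peterson--Thom property up to multiplicity two: all the amenable subalgebras containing a given diffuse subalgebra are intertwined into a single amenable subalgebra of $M_2(L(G))$. In particular, an irreducible hyperfinite subfactor lies in at most three maximal amenable subalgebras.

We obtain the Peterson--Thom property itself for subalgebras with diffuse center, and for subalgebras sharing a sufficiently regular unitary. The proofs use no random matrices or entropy, and apply to groups with property (T).
\end{abstract}
\maketitle

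\section{Introduction}

Ozawa's solidity theorem \cite{Oz04} turned the amenability of the boundary action of a hyperbolic group $G$ into a statement about $L(G)$: diffuse subalgebras have amenable relative commutants. Chifan and Sinclair \cite{CS13}, building on work of Ozawa and Popa \cite{OP10} and using weak amenability, extended this from commutants to normalizers of diffuse amenable subalgebras. Recently, Chifan, Toyosawa and Yang \cite{CTY26} proved that finitely generated relatively hyperbolic groups with exact peripheral subgroups are relatively bi-exact, and deduced relative solidity and primeness.

These results reflect one fact about hyperbolic groups. An infinite amenable subgroup preserves a canonical pair of boundary points, and so it lies in a unique maximal amenable subgroup. The full analogue of this fact was conjectured for free group factors by Peterson and Thom \cite{PT11}. We consider it for the class $\mathcal C$ of finitely generated ICC groups that are hyperbolic relative to a finite, possibly empty, family of finitely generated virtually nilpotent subgroups. This class contains all ICC hyperbolic groups and all ICC lattices in rank one simple Lie groups.

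\begin{mainconj}\label{conj}
Let $G\in\mathcal C$. If $Q_1,Q_2\subseteq L(G)$ are amenable von Neumann subalgebras and $Q_1\cap Q_2$ is diffuse, then $Q_1\vee Q_2$ is amenable.
\end{mainconj}

For free groups, Hayes \cite{Ha22} reduced the conjecture to a strong convergence statement for random matrices, which was proved by Belinschi and Capitaine \cite{BC22} and by Bordenave and Collins \cite{BoC23}. See \cite{HJK23} for its many consequences. That proof shows that nonamenable subalgebras have positive $1$-bounded entropy, and it depends on the abundance of matrix models of a free group. Factors with property (T) are strongly $1$-bounded \cite{HJK21}, and no such supply of models is available for them. For general hyperbolic groups, the closest result we know is due to Ariza Mej\'ia, Chifan, Fern\'andez Quero and Ioana \cite{ACFI26}. It settles Conjecture~\ref{conj} when $Q_1=L(H)$ for a maximal amenable \emph{subgroup} $H<G$.

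\vskip 0.08in
Conjecture~\ref{conj} asserts that one amenable subalgebra of $L(G)$ contains every amenable extension of a given diffuse subalgebra $A$. Our main result provides such an algebra inside $M_2(L(G))$, with no assumption on the position of $A$.

\begin{maintheorem}\label{main}
Let $G\in\mathcal C$, $M=L(G)$, and let $A\subseteq M$ be diffuse and amenable. There exist a projection $p\in M_2(M)$, an amenable von Neumann subalgebra $\sP\subseteq pM_2(M)p$ and a unital $*$-homomorphism $\theta\colon A\to\sP$ with the following property. For every amenable $Q$ with $A\subseteq Q\subseteq M$ there are a row $v\in M_{1,2}(M)p$ and a $*$-homomorphism $\pi\colon Q\to\sP$ such that
\[
vv^*=1,\qquad xv=v\pi(x)\quad(x\in Q),\qquad av=v\theta(a)\quad(a\in A).
\]
\end{maintheorem}

The method also gives an explicit bound on the number of maximal amenable extensions.

\begin{maincor}\label{three}
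If in addition $A'\cap M=\C1$, then at most three maximal amenable subalgebras of $M$ contain $A$.
\end{maincor}

In two general situations the ambiguity disappears, and Conjecture~\ref{conj} holds as stated. The first one covers all diffuse subalgebras of type I.

\begin{maintheorem}\label{centers}
Let $G\in\mathcal C$ and let $(Q_i)_{i\in I}$ be amenable subalgebras of $L(G)$ with diffuse centers. Join $i$ to $j$ when $Q_i\cap Q_j$ is diffuse. If the resulting graph is connected, then the $Q_i$ and their normalizers generate an amenable von Neumann algebra.
\end{maintheorem}

The second one allows arbitrary amenable subalgebras, provided they share a regular element. We write $y(h)$ for the Fourier coefficients of $y\in L(G)$ and $|h|$ for the word length.

\begin{maintheorem}\label{smooth}
Let $G\in\mathcal C$ and let $w\in L(G)$ be a unitary whose distribution has bounded density with respect to Lebesgue measure. Assume that $\sum_h|h|^2|w^k(h)|^2\le c_0^2k^2$ for some $c_0>0$ and all $k\in\mathbb Z$. Then $w$ lies in a unique maximal amenable subalgebra of $L(G)$. In particular, so does every self-adjoint element of $\C G$ whose distribution has bounded density.
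\end{maintheorem}

We do not prove Conjecture~\ref{conj} in full. The case that remains open is described at the end of the paper.

\vskip 0.08in
The results follow from a noncommutative version of a theorem of Adams \cite{Ad94}: an invariant field of boundary measures for an aperiodic subrelation of an orbit relation of a hyperbolic group is supported on at most two points. Bowen \cite{Bo18} proved the Peterson--Thom property for such equivalence relations. Following Boutonnet and Carderi \cite{BoCa15}, we replace invariant measures by $A$-central states on the boundary crossed product. Theorem~\ref{twopoint} says that all these states live in one representation, whose \emph{dimension over $M$ is at most two}. The algebra $\sP$ is the commutant of this representation.

The geometric input is an approximate Cotlar identity. The exact identity for free groups is due to Mei and Ricard \cite{MR17}; see \cite{GPX22} for groups acting on tree-like structures. Our observation is that, tested against bounded vectors, the identity is continuous in its two multipliers. It therefore extends from functions on the boundary to the whole von Neumann algebra generated by these functions and $M$. That algebra is a variant of the normal bidual of Ding, Kunnawalkam Elayavalli and Peterson \cite{DKEP23}. The two-point bound also parallels the duplicity phenomenon for boundary realizations of irreducible representations of free groups, studied by Kuhn and Steger \cite{KS01} and by Hebisch, Kuhn and Steger \cite{HKS22}.

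\section{Preliminaries on the Floyd Compactification}

Throughout, $G\in\mathcal C$ is equipped with a finite symmetric generating set, $M=L(G)$ has trace $\tau$ and canonical unitaries $\lambda_g$, and $L^2(M)=\ell^2G$. Subalgebras of $M$ are unital von Neumann subalgebras unless they are written as corners. Inner products are linear in the first variable.

For $0<\kappa<1$, give the edge $\{g,gs\}$ of the Cayley graph the length $\kappa^{\min(|g|,|gs|)}$ and let $d$ be the resulting metric on $G$. The completion $Z=G\sqcup\partial G$ is the \emph{Floyd compactification}. It is compact, and left translations extend to homeomorphisms of $Z$. We use two known facts.

\begin{thm}\label{known}
\begin{enumerate}
\item \emph{(\cite{Jo90,dlH88,DS05})} $G$ has rapid decay: there are $c,s>0$ such that $\|y\|\le c(1+n)^s\|y\|_2$ for all $y\in\C G$ supported in the ball of radius $n$.
\item \emph{(\cite{Ge12,Oz06})} For some $\kappa$, the action $G\curvearrowright\partial G$ is topologically amenable.
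\end{enumerate}
\end{thm}

For (2), Gerasimov \cite{Ge12} provides an equivariant continuous map from $\partial G$ to the Bowditch boundary. The action on the latter is amenable by \cite{Oz06}, since the peripheral subgroups are amenable. We fix such a $\kappa$ and put
\[
B=C(Z)\rtimes G .
\]
The full crossed product is an extension of the nuclear algebra $C(\partial G)\rtimes G$ by the compact operators. Hence it is nuclear and coincides with the reduced one \cite[Chapter 4]{BO08}.

Part (1) of the next lemma is Karlsson's lemma \cite{Ka03}.

\begin{lemma}\label{geometry}
There is $c>0$ such that the following hold.
\begin{enumerate}
\item If a word geodesic from $g$ to $g'$ is at distance $r$ from $1$, then $d(g,g')\le c\kappa^{r/2}$.
\item $\min\{d(hz,h),\,d(z,h^{-1})\}\le c\kappa^{|h|/4}$ for all $h\in G$ and $z\in Z$.
\item For each $\delta>0$ there is $c_\delta$ such that $\#\{h:|h|\le L,\ d(hz,h)>\delta\}\le c_\delta L$ for all $z\in Z$ and $L\ge1$.
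\end{enumerate}
\end{lemma}

\begin{proof}
(1) A vertex of the geodesic at distance $j$ from a point closest to $1$ has length at least $\max(r,j-r)$. Summing over the edges bounds $d(g,g')$ by a constant times $(1+r)\kappa^r$.

By continuity, it suffices to prove (2) and (3) for $z\in G$.

(2) Let $r_1,r_2$ be the distances from $1$ to geodesics $[h,hz]$ and $[h^{-1},z]$. Then $|z|\ge|h|+|hz|-2r_1$ and $|hz|\ge|h|+|z|-2r_2$. Thus $r_1+r_2\ge|h|$, and (1) applies.

(3) Fix a geodesic $\gamma$ from $1$ to $z$ and apply (1) to $h\gamma$. If $d(hz,h)>\delta$, then $h^{-1}$ is within some distance $r=r(\delta)$ of $\gamma$. If also $|h|\le L$, it is within distance $r$ of one of the first $L+r+1$ vertices of $\gamma$.
\end{proof}

The algebra $B$ acts on $\ell^2G$, with $C(Z)$ acting by multiplication. We write this action as $b\lt y$, to distinguish it from the product $by$ in $B$ when $y\in\C G$. There is also the right action $y\rt b=(b^*\lt y^*)^*$. Thus $\lambda_g\lt y=\lambda_gy$, $y\rt\lambda_g=y\lambda_g$, and for $f\in C(Z)$,
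\[
(f\lt y)(h)=f(h)y(h),\qquad (y\rt f)(h)=f(h^{-1})y(h).
\]

\begin{prop}\label{cotlar0}
Let $f,f'$ be Lipschitz functions on $Z$. For $y\in\C G$ define
\[
R(y)=fyf'-(f\lt y)f'-f(y\rt f')+f\lt y\rt f'\ \in B .
\]
There is a summable sequence $(\varepsilon_k)$, independent of $y$, such that $\|R(y)\|\le\sum_k\varepsilon_k\|y1_{\{|h|=k\}}\|_2$.
\end{prop}

\begin{proof}
We have $R(y)=\sum_hy(h)\lambda_hc_h$, where
\[
c_h(z)=\big(f(hz)-f(h)\big)\big(f'(z)-f'(h^{-1})\big).
\]
By Lemma~\ref{geometry}(2), $\|c_h\|_\infty\le c'\kappa^{|h|/4}$ for some $c'$. The triangle inequality in a regular representation of $B$ gives $\|R(y)\|\le\|\sum_h|y(h)|\,\|c_h\|_\infty\lambda_h\|$. Now apply Theorem~\ref{known}(1) on each sphere.
\end{proof}

As in \cite{MR17}, this yields an $L^4$ estimate.

\begin{lemma}\label{L4}
For Lipschitz $f$ there is $c_f$ such that $\|f\lt x\|_4\le c_f\|x\|$ for all $x\in M$.
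\end{lemma}

\begin{proof}
Put $\zeta=f\lt x$. For $y\in\C G$ we have $\tau(y\zeta\zeta^*)=\langle(\bar fyf)\lt x,x\rangle$. By Proposition~\ref{cotlar0} for the pair $(\bar f,f)$, this equals
\[
\langle\zeta,(\bar f\lt y)^*x\rangle+\langle(y\rt f)x,\zeta\rangle-\langle(\bar f\lt y\rt f)x,x\rangle+\langle R(y)\lt x,x\rangle .
\]
Each term is bounded by $\|y\|_2\|x\|^2$ times a constant depending only on $f$. Hence $\|\zeta\zeta^*\|_2\le c_f^2\|x\|^2$.
\end{proof}

The last lemma of this section is needed only for Theorem~\ref{smooth}. Let $p_L$ be the projection of $\ell^2G$ onto the span of the ball of radius $L$.

\begin{lemma}\label{HS}
Let $B$ act on a Hilbert space $H$ and let $V\colon\ell^2G\to H$ be a $G$-equivariant isometry. For $b\in B$ put $T_by=bVy-V(b\lt y)$. For every $\varepsilon>0$ there are an operator $T'$ and a constant $c_1$ such that $\|T_b-T'\|\le\varepsilon$ and $\|T'p_L\|_{\HS}^2\le c_1L$ for all $L\ge1$.
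\end{lemma}

\begin{proof}
Since $\|T_b\|\le2\|b\|$ and $T_{\lambda_gf}=\lambda_gT_f$, we may assume that $b=f\in C(Z)$ is real. Let $P_j$ be the spectral projection of $f$ for the interval $[jt,(j+1)t)$, in either representation. Then $T_f$ is within $2t$ of $\sum_{j,k}(j-k)tP_jVP_k$, and the terms with $|j-k|=1$ contribute at most $2t$ in norm. Take $t=\varepsilon/4$ and let $T'$ be the finite sum of the terms with $|j-k|\ge2$.

Let $\nu$ be the probability measure on $Z$ defined by the vector $V\delta_1$. For $|j-k|\ge2$,
\[
\|P_jVP_kp_L\|_{\HS}^2\le\int_Z\#\{h:|h|\le L,\ |f(hz)-f(h)|\ge t\}\,d\nu(z).
\]
This is $O(L)$ by uniform continuity of $f$ and Lemma~\ref{geometry}(3).
\end{proof}

\section{The Two-Point Theorem}

Call a representation of $B$ \emph{normal} if its restriction to $C^*_r(G)$ extends to a normal representation of $M$. Let $\sN$ be the von Neumann algebra generated by $B$ in the direct sum of all cyclic normal representations. Every normal representation of $B$ extends to a normal representation of $\sN$. The algebra $\sN$ contains $M$ as a von Neumann subalgebra, and it is injective because $B$ is nuclear.

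For $A\subseteq M$, let $\sS(A)$ be the set of normal positive functionals $\varphi$ on $\sN$ that are $A$-central and satisfy $\varphi|_M\le c\tau$ for some $c$. If $(H,\eta)$ is the GNS pair of $\varphi\in\sS(A)$, then $H$ is an $\sN$-$A$-bimodule with $(b\eta)a=ba\eta$. The vector $x\eta$ is defined for all $x\in L^2(M)$.

\subsection{A Cotlar identity at infinity}

Fix a free ultrafilter $\omega$ and a standard diffuse probability space $\Omega$. Let $\bM=(L^\infty(\Omega)\bar\otimes M)^\omega$ be the tracial ultrapower and $E_M\colon\bM\to M$ the trace preserving expectation. Put
\[
K=L^2(\bM)\ominus L^2\big(L^\infty(\Omega)^\omega\bar\otimes M\big),\qquad K_\infty=K\cap\bM .
\]
Thus $K$ consists of the $(y_n)\in L^2(\bM)$ with $\lim_\omega\|y_n(h)\|_{L^2(\Omega)}=0$ for every $h\in G$, and $K_\infty$ is dense in $K$. We apply $\lt$ and $\rt$ to each $y_n$, pointwise on $\Omega$.

\begin{lemma}\label{bimodule}
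The actions $\lt$ and $\rt$ of $B$ preserve $K$ and extend to a normal $\sN$-$\sN$-bimodule structure on $K$. The subalgebra $M$ acts by left and right multiplication.
\end{lemma}

\begin{proof}
A sequence bounded in $L^4$ is uniformly $L^2$-approximated by its truncations. So Lemma~\ref{L4} shows that $f\lt\bM\subseteq L^2(\bM)$ for Lipschitz $f$, and hence $B$ preserves $L^2(\bM)$. It also preserves $L^2(L^\infty(\Omega)^\omega)\otimes\ell^2G$, and therefore $K$. This representation is normal, since $L^2(\bM)$ is a normal $M$-module. Taking adjoints gives the same statements for $\rt$.

It remains to check that the two actions commute. Functions commute with functions, and group elements with group elements. The vector $(f\lt y)\lambda_g-f\lt(y\lambda_g)$ has coefficient $(f(h)-f(hg))y(h)$ at $hg$, and $d(h,hg)\to0$ as $h\to\infty$. So it vanishes for $y\in K$. The remaining case is the adjoint of this one.
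\end{proof}

For $\varphi\in\sS(A)$ with GNS pair $(H,\eta)$, let $\bH$ be the Hilbert space ultrapower of $L^2(\Omega;H)$. By normality, $y\zeta=(y_n\zeta)\in\bH$ is well defined for $y\in\bM$ and $\zeta\in H$. The map $y\mapsto y\eta$ extends boundedly to $L^2(\bM)$, and $\langle y\eta,\zeta\rangle=\langle E_M(y)\eta,\zeta\rangle$ for $\zeta\in H$. If $u=(u_n)$ with $u_n\colon\Omega\to\sU(A)$, then right multiplication by $u$ is a unitary operator on $\bH$, and $\eta u=u\eta$.

\begin{prop}\label{cotlar}
In this setting, for all $y\in K_\infty$ and $b,b'\in\sN$,
\begin{equation}\label{C}
\langle yb'\eta,(b^*\eta)u\rangle=\langle b'\eta,(b\lt y)^*u\eta\rangle+\langle(y\rt b')\eta,(b^*\eta)u\rangle-\langle(b\lt y\rt b')\eta,u\eta\rangle .
\end{equation}
\end{prop}

\begin{proof}
First let $b=\lambda_gf$ and $b'=f'\lambda_{g'}$ with $f,f'$ Lipschitz. By Kaplansky's theorem, $y$ is represented by a bounded sequence $y_n$ in the algebraic tensor product $L^\infty(\Omega)\odot\C G$. Pointwise on $\Omega$,
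\[
by_nb'=(b\lt y_n)b'+b(y_n\rt b')-\lambda_g(f\lt y_n\rt f')\lambda_{g'}+\lambda_gR(y_n)\lambda_{g'} .
\]
Since $y\in K$, Proposition~\ref{cotlar0} shows that $\|R(y_n)\|\to0$ in $L^2(\Omega)$ along $\omega$. Apply both sides to $\eta$, pair with $u_n\eta$, and use $b^*u_n\eta=(b^*\eta)u_n$. In the limit this gives \eqref{C}.

Each term of \eqref{C} is bilinear in $(b,b')$. Since $y$ and $u$ are bounded, each term is also separately continuous for the strong$^*$ topology on bounded subsets of $\sN$. Kaplansky's theorem now gives \eqref{C} for all $b,b'\in\sN$.
\end{proof}

\subsection{The canonical central state}

For the rest of this section $A\subseteq M$ is diffuse and amenable. We put
\[
C=A'\cap M,\qquad D=A'\cap\sN .
\]

\begin{defn}
An \emph{averaging sequence} for $A$ is a sequence of random unitaries $u_n\colon\Omega\to\sU(A)$ such that
\begin{enumerate}
\item $u_n$ and $u_n^*$ have the same law;
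\item there is a group $\mathcal G\subseteq\sU(A)$ generating $A$ such that, for each $a\in\mathcal G$, the total variation distance between the laws of $au_n$ and $u_n$ tends to $0$.
\end{enumerate}
\end{defn}

Such sequences exist. By Connes' theorem \cite{Co76}, $A$ is generated by an increasing sequence of finite dimensional subalgebras $A_n$, and we can take $u_n$ Haar distributed in $\sU(A_n)$.

Fix an averaging sequence and put $u=(u_n)\in\bM$. By (1), condition (2) also holds for $u_na$. Moreover $u\in K$. Indeed, the weak limit along $\omega$ of the operators $\mathbb E\big(\langle\,\cdot\,,u_n\rangle u_n\big)$ on $L^2(M)$ is of trace class and commutes with the diffuse algebra $A$, so it is zero.

We define two maps on $\sN$. The first is
\[
E(b)=\lim_\omega\mathbb E(u_n^*bu_n)\qquad\text{(weak$^*$ limit)}.
\]
It is a conditional expectation onto $D$, which preserves every $\varphi\in\sS(A)$ and restricts on $M$ to the trace preserving expectation $E_C$. The second is determined by
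\[
\langle\alpha(b)m,m'\rangle=\langle b\lt(um),um'\rangle\qquad(m,m'\in M).
\]
This compression commutes with the right action of $M$. So $\alpha\colon\sN\to M$ is normal, unital and completely positive, and $\alpha(b)=E_M(u^*(b\lt u))$.

\begin{lemma}\label{alpha}
The map $\alpha$ is a conditional expectation onto $C$, and $\alpha(b)=E_M((u\rt b)u^*)$. The state $\varphi_A=\tau\circ\alpha$ is central for both $A$ and $C$, and it restricts to $\tau$ on $M$. Moreover $\alpha\circ E=\alpha$.
\end{lemma}

\begin{proof}
The numbers defining $\alpha(b)$ do not change when $u$ is replaced by $u^*$, $au$ or $ua$ with $a\in\mathcal G$. This is clear for $b\in B$ and follows for $b\in\sN$ by normality. The replacement by $u^*$ gives the stated formula. The replacement by $au$ gives $\alpha(a^*ba)=\alpha(b)$, so $\varphi_A$ is $A$-central. The replacement by $ua$ gives $\alpha(b)\in C$.

Since $u$ commutes with $C$, the map $\alpha$ is $C$-bimodular, and so $\varphi_A$ is $C$-central. For $m\in M$ we have $\varphi_A(m)=\tau(u^*mu)=\tau(m)$. Finally, $\tau(\alpha(E(b))c)=\varphi_A(E(bc))=\tau(\alpha(b)c)$ for all $c\in C$.
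\end{proof}

Put $m(b,b')=E_M(u^*(b\lt u\rt b'))\in L^2(M)$. Take $y=u$ in \eqref{C}. The left side is $\varphi(E(b)b')$, and the first term on the right is $\varphi(\alpha(b)b')$. The second term equals $\langle(u\rt b')u^*\eta,b^*\eta\rangle$, which is $\varphi(b\alpha(b'))$ by Lemma~\ref{alpha}. Hence
\begin{equation}\label{I}
\varphi(E(b)b')=\varphi(\alpha(b)b')+\varphi(b\alpha(b'))-\varphi(m(b,b'))
\qquad\big(\varphi\in\sS(A),\ b,b'\in\sN\big).
\end{equation}

From now on, $(H,\xi)$ is the GNS pair of $\varphi_A$ and $z=z_A\in D$ is the support of $\varphi_A$. Then $H$ is an $\sN$-$C$-bimodule, and $b\xi=0$ if and only if $bz=0$. We call $\zeta\in H$ \emph{central} if $a\zeta=\zeta a$ for all $a\in A$.

\begin{prop}\label{grading}
\begin{enumerate}
\item Every $\varphi\in\sS(A)$ is supported in $z$. In particular, $z_A$ does not depend on the averaging sequence.
\item The projection $z$ is central in $D$.
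\item If $b,b'\in D$ and $\alpha(b)=\alpha(b')=0$, then $bb'z=\alpha(bb')z$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) Let $b=1-z$. Then $\|b\lt u\|^2=\varphi_A(b)=0$, so $\alpha(b)=0$ and $m(b,b)=0$. Now \eqref{I} gives $\varphi(b)=0$.

Before proving (2) and (3), let $H_0$ be the space of central vectors. For $\zeta\in H_0$, the functional $\langle\,\cdot\,\zeta,\zeta\rangle$ on $M$ has a density in $L^1(C)$. Multiplying $\zeta$ on the left by spectral projections of this density, we see that the $\zeta\in H_0$ whose vector functional lies in $\sS(A)$ form a dense subspace of $H_0$.

(2) By (1) and this density statement, $H_0\subseteq zH$. For $d\in D$ we have $d\xi\in H_0$, so $(1-z)dz=0$.

(3) Put $m=m(b,b')$. By \eqref{I}, $\varphi(bb')=-\varphi(m)$ for all $\varphi\in\sS(A)$. The functionals $\varphi_A(c^*\cdot c)$ with $c\in C$ show that $E_C(m)=-\alpha(bb')$. Every $\varphi\in\sS(A)$ has a density in $C$ when restricted to $M$, so $\varphi(m)=\varphi(E_C(m))$. Thus $d=bb'-\alpha(bb')$ is annihilated by all of $\sS(A)$. By density, $\langle d\zeta,\zeta\rangle=0$ on $H_0$. Since $d$ preserves $H_0$, we get $d\xi=0$.
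\end{proof}

\subsection{The dimension bound}

The next theorem is the core of the paper. Its bound is attained when $G$ is hyperbolic and $A$ is generated by a group element of infinite order. In that case $H$ is the sum of two copies of $\ell^2G$, one for each fixed point of the element.

\begin{thm}\label{twopoint}
$\dim_MH\le2$.
\end{thm}

\begin{proof}
Let $H^\perp=H\ominus\overline{M\xi}$, which is an $M$-$C$-subbimodule. Let $\Tr$ be the canonical trace on the commutant of $M$ in $\mathbb B(H^\perp)$, and let $\rho(c)$ denote right multiplication by $c\in C$. We show that $\Tr(\rho(c))\le\tau(c)$ for all $c\in C_+$. The case $c=1$ is the theorem.

Suppose this fails. The map $c\mapsto\Tr(\rho(c))$ is a normal tracial weight on $C$. So there is a nonzero central projection $e\in C$ such that
\begin{equation}\label{contra}
\Tr(\rho(c))>\tau(c)\qquad\text{for all nonzero }c\in(Ce)_+ .
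\end{equation}
In particular $H^\perp e\ne0$.

\smallskip
\noindent\emph{Step 1: frames.} The $M$-submodule $\mathcal E=\sN\xi\cap H^\perp$ is dense in $H^\perp$. To see this, let $b\in\sN$ and let $x\xi$, with $x\in L^2(M)$, be the projection of $b\xi$ onto $\overline{M\xi}$. Choose projections $f_j\nearrow1$ in $M$ with $f_jx\in M$. Then $f_j(b-x)\xi\in\mathcal E$ converges to $b\xi-x\xi$.

Call $\zeta_1,\dots,\zeta_n\in\mathcal E$ a \emph{frame} if their Gram matrix as vectors of a left $M$-module, an element of $L^1(M_n(M))_+$, is a projection. Let $\Gamma$ be the Gram matrix of an arbitrary $n$-tuple in $\mathcal E$. Multiplying the tuple by the bounded matrix $\Gamma^{-1/2}1_{[t,\infty)}(\Gamma)$ produces a frame. As $t\to0$, the submodules generated by these frames increase to the one generated by the tuple. Consequently
\begin{equation}\label{frames}
\Tr(\rho(c))=\sup\sum_k\langle\zeta_kc,\zeta_k\rangle\qquad(c\in C_+),
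\end{equation}
where the supremum is taken over all frames. Every frame also satisfies $\|\sum_ky_k\zeta_k\|^2\le\sum_k\|y_k\|_2^2$ for $y_k\in\bM$.

\smallskip
\noindent\emph{Step 2: a Bessel inequality.} Let $b\xi$ and $b'\xi$ lie in $H^\perp$, and apply \eqref{C} to the pair $(b^*,b')$ with $\eta=\xi$. The first term on the right vanishes because $b'\xi\perp M\xi$. The second vanishes because $(b\xi)u_n$ takes values in $H^\perp$. What is left is
\[
\langle yb'\xi,(b\xi)u\rangle=-\langle y,\,b\lt u\rt b'^*\rangle\qquad(y\in K_\infty).
\]
Let $\zeta_k=b_k\xi$ be a frame. For all $y_k\in K_\infty$ we obtain
\[
\Big|\sum_k\langle y_k,\,b\lt u\rt b_k^*\rangle\Big|\le\|b\xi\|\Big(\sum_k\|y_k\|_2^2\Big)^{1/2}.
\]
Since $K_\infty$ is dense in $K$, it follows that
\begin{equation}\label{bessel}
\sum_k\|b\lt u\rt b_k^*\|^2\le\|b\xi\|^2 .
\end{equation}

\smallskip
\noindent\emph{Step 3: there is $b\in\sN e$ with $0\ne b\xi\in H^\perp$ and $E(b^*b)\xi=\alpha(b^*b)\xi$.} First note that if $d\in D$ and $\alpha(d)=0$, then $d\xi\in H^\perp$. Indeed, $\varphi_A(md)=\varphi_A(E_C(m)d)=0$ for all $m\in M$.

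Suppose that $H^\perp e$ contains a nonzero central vector $\zeta$. We have $\langle x\xi,\zeta\rangle=\langle E(x)\xi,\zeta\rangle$ for all $x\in\sN$, so $\langle d\xi,\zeta\rangle\neq0$ for some $d\in D$. Put $b=(d-\alpha(d))e\in D$. Then $\alpha(b)=0$ and $\langle b\xi,\zeta\rangle=\langle d\xi,\zeta\rangle\ne0$. By Proposition~\ref{grading}(3), $E(b^*b)\xi=b^*b\xi=\alpha(b^*b)\xi$.

Suppose instead that $H^\perp e$ contains no nonzero central vector. By Step 1 there is $b\in\sN e$ with $0\neq b\xi\in H^\perp$. The vector $(E(b^*b)-\alpha(b^*b))\xi$ is central and lies in $H^\perp e$, so it is zero.

\smallskip
\noindent\emph{Step 4: conclusion.} Take $b$ as in Step 3, and put $x=b^*b$ and $c=\alpha(x)$. Then $c\in(Ce)_+$ and $\tau(c)=\|b\xi\|^2>0$. For every $x'\in\sN$,
\[
\varphi_A(E(x)x')=\langle x'\xi,E(x)\xi\rangle=\varphi_A(\alpha(x)x').
\]
So two terms cancel in \eqref{I}, and we get
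\[
\langle x\lt u\rt x',u\rangle=\tau(m(x,x'))=\varphi_A(x\alpha(x'))=\tau(c\,\alpha(x'))=\varphi_A(x'c).
\]
For $x'=b_k^*b_k$ this reads $\|b\lt u\rt b_k^*\|^2=\langle\zeta_kc,\zeta_k\rangle$. Now \eqref{frames} and \eqref{bessel} give $\Tr(\rho(c))\le\tau(c)$, contradicting \eqref{contra}.
\end{proof}

\section{Amenable Extensions and the Peterson--Thom Property}

\subsection{A single amenable algebra for all extensions}

We keep the notation of the previous section. By Theorem~\ref{twopoint}, the commutant $\sN'$ of $\sN$ in $\mathbb B(H)$ is finite, since it is contained in the commutant of $M$. It is injective because $\sN$ is. The vector $\xi$ is cyclic and separating for $z\sN z$ acting on $zH$, so $z\sN z$ is anti-isomorphic to its commutant $\sN'z$. Therefore
\begin{equation}\label{finite}
z_A\sN z_A\ \text{ is finite and injective.}
\end{equation}
If $A\subseteq Q$ with $Q$ amenable, then $\varphi_Q\in\sS(A)$. So $z_Q\le z_A$ by Proposition~\ref{grading}(1).

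\begin{proof}[Proof of Theorem~\ref{main}]
Since $M$ is a II$_1$ factor and $\dim_MH\le2$, we can identify the left $M$-module $H$ with $M_{1,2}(L^2M)p$ for a projection $p\in M_2(M)$. The commutant of $M$ is then given by right multiplication by $pM_2(M)p$. Let $\sP$ be the subalgebra corresponding to $\sN'$; it is amenable. The right action of $A$ on $H$ defines $\theta\colon A\to\sP$.

Let $Q\supseteq A$ be amenable. The state $\varphi_Q$ is supported in $z$, and $z\sN z$ is in standard form on $zH$. So $\varphi_Q$ is the vector state of a unique vector $v$ in the natural cone. Since $Az$ lies in the centralizer of $\varphi_A$, the right action of $a\in A$ on $zH$ is $Ja^*J$, where $J$ is the modular conjugation. As $\varphi_Q$ is $A$-central, uniqueness of $v$ gives $av=v\theta(a)$.

The condition $\varphi_Q|_M=\tau$ means that the row $v$ satisfies $vv^*=1$. Finally, $\overline{\sN v}$ is the GNS space of $\varphi_Q$, so it carries a right action of $Q$ commuting with $\sN$. Extending this action by zero gives $\pi\colon Q\to\sP$ with $v\pi(x)=xv$ for $x\in Q$.
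\end{proof}

To each diffuse amenable $A\subseteq M$ we attach the von Neumann algebra
\[
\widehat A=\{x\in M:xz_A=z_Ax\}.
\]
It plays the role of the stabilizer of the limit set.

\begin{prop}\label{envelope}
\begin{enumerate}
\item $\widehat A$ is amenable and contains the normalizer of $A$. In particular it contains $A$ and $A'\cap M$.
\item If two diffuse amenable subalgebras $A_1,A_2\subseteq M$ commute, then $z_{A_1}=z_{A_2}$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The normal $*$-homomorphism $\widehat A\to z_A\sN z_A$, $x\mapsto xz_A$, is faithful because $\varphi_A|_M=\tau$. Von Neumann subalgebras of a finite injective algebra are injective, so $\widehat A$ is amenable by \eqref{finite}. By Proposition~\ref{grading}(1), $z_A$ is the largest support of an element of $\sS(A)$. Hence it commutes with every unitary of $M$ that normalizes $A$.

(2) By Lemma~\ref{alpha}, $\varphi_{A_1}$ is central for $A_1'\cap M\supseteq A_2$. Thus $z_{A_1}\le z_{A_2}$, and the reverse inequality follows by symmetry.
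\end{proof}

For hyperbolic groups, part (1) reproves the strong solidity theorem of \cite{CS13} without weak amenability.

\begin{proof}[Proof of Corollary~\ref{three}]
Here $C=\C1$, and we claim that $\dim Dz\le2$. If $Dz\ne\C z$, choose a self-adjoint $h\in D$ with $\alpha(h)=0$ and $hz\ne0$. By Proposition~\ref{grading}, we may scale $h$ so that $h^2z=z$. Every $b\in D$ with $\alpha(b)=0$ then satisfies $bz=h(hbz)\in\C hz$, which proves the claim.

So $Dz$ has at most three nonzero projections. If $Q\supseteq A$ is maximal amenable, then $z_Q$ is one of them. By Proposition~\ref{envelope}(1) we have $Q=\widehat Q$, which is determined by $z_Q$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{centers}]
Every diffuse subalgebra $A\subseteq Q_i$ commutes with the center $\mathcal Z(Q_i)$. So $z_A=z_{\mathcal Z(Q_i)}$ by Proposition~\ref{envelope}(2). Taking $A=Q_i$ and $A=Q_i\cap Q_j$ shows that $z_{Q_i}=z_{Q_j}$ whenever $i$ and $j$ are adjacent. By connectedness, all the algebras $\widehat{Q_i}$ coincide. This amenable algebra contains the normalizer of each $Q_i$.
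\end{proof}

\subsection{Extensions of a regular unitary}

\begin{proof}[Proof of Theorem~\ref{smooth}]
Let $A=W^*(w)$, which is diffuse and abelian. We use the averaging sequence $u_n=w^k$, where $k$ is uniformly distributed in $\{-n,\dots,n\}$. It suffices to show that every amenable $Q\supseteq A$ is contained in $\widehat A$.

Let $e_0\in\mathcal Z(Q)$ be the projection onto the diffuse part of the center. The diffuse abelian algebra $\mathcal Z(Q)e_0\oplus A(1-e_0)$ commutes with $A$ and with $Qe_0$. Hence $Qe_0\subseteq\widehat A$ by Proposition~\ref{envelope}.

Now let $e$ be an atom of $\mathcal Z(Q)$, so that $Qe$ is a II$_1$ factor. It commutes with $z_Q$, and $e$ commutes with $z_A$. Put $q=z_A-z_Q$ and $\beta=\varphi_A(qe)$. We will show that $\beta=0$. Then $z_Ae=z_Qe$, which gives $Qe\subseteq\widehat A$.

Suppose that $\beta>0$ and fix $0<\varepsilon<\beta$. Let $\eta$ be the GNS vector of $\varphi_Q$, so that $q\eta=0$. By Kaplansky's theorem there is a contraction $b\in B$ with
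\[
\|b\eta\|\le\varepsilon,\qquad\varphi_A(eb^*be)\ge\beta-\varepsilon .
\]
Apply Lemma~\ref{HS} to $b$, $\varepsilon$ and the isometry $Vy=y\eta$, to obtain $T'$ and $c_1$. Let $v_1,\dots,v_J\in\sU(Qe)$, to be chosen later. Write $\mathbb E_n$ for the average over the elements $y=w^kv_j$ with $|k|\le n$ and $1\le j\le J$.

\smallskip
\noindent\emph{Lower bound.} Each such $y$ is a contraction in $Q$, so $\|by\eta\|=\|(b\eta)y\|\le\varepsilon$. On the other hand,
\[
\lim_\omega\mathbb E_n\|b\lt y\|_2^2=\frac1J\sum_j\langle\alpha(b^*b)v_j,v_j\rangle=\varphi_A(eb^*be).
\]
Therefore
\begin{equation}\label{lower}
\lim_\omega\big(\mathbb E_n\|T_by\|^2\big)^{1/2}\ge\sqrt{\beta-\varepsilon}-\varepsilon .
\end{equation}

\smallskip
\noindent\emph{Upper bound.} Put $L=c_0n/\varepsilon$. By hypothesis, $\|(1-p_{L'})w^k\|_2\le c_0n/L'$ for $|k|\le n$ and $L'>0$. Approximating $v_j$ in $\|\cdot\|_2$ by contractions in $\C G$, we get $\|(1-p_L)y\|_2\le\varepsilon+o(1)$ as $n\to\infty$, uniformly in $k$ and $j$. Since $\|T_b\|\le2$,
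\begin{equation}\label{upper}
\|T_by\|\le3\varepsilon+\|T'p_Ly\|+o(1).
\end{equation}

Let $\sigma=\mathbb E_n\big(\langle\,\cdot\,,y\rangle y\big)$, and let $c_2$ bound the density of the distribution of $w$. Then $\sum_{l\in\mathbb Z}|\tau(w^lx)|^2\le c_2\|E_A(x)\|_2^2$ for all $x\in M$. Hence
\[
\|\sigma\|_{\HS}^2\le\frac{c_2\,\delta^2}{2n+1},\qquad\text{where}\quad\delta^2=\frac1{J^2}\sum_{j,j'}\|E_A(v_jv_{j'}^*)\|_2^2 .
\]
It follows that
\[
\mathbb E_n\|T'p_Ly\|^2\le\|T'\|\,\|T'p_L\|_{\HS}\|\sigma\|_{\HS}\le(2+\varepsilon)\Big(\frac{c_0c_1c_2}{2\varepsilon}\Big)^{1/2}\delta .
\]

No corner of the II$_1$ factor $Qe$ intertwines into the abelian algebra $A$. By Popa's criterion \cite[Theorem 2.1 and Corollary 2.3]{Po06}, there is a sequence of unitaries $v\in\sU(Qe)$ along which $\|E_A(vx)\|_2\to0$ for all $x\in M$. Choosing $J$ large and the $v_j$ inductively, we can make $\delta$ arbitrarily small. The constant $c_1$ does not depend on this choice. So \eqref{lower} and \eqref{upper} give $\sqrt{\beta-\varepsilon}\le4\varepsilon$, which is false for small $\varepsilon$. Thus $\beta=0$.

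Finally, let $x=x^*\in\C G$ have bounded density, and let $N$ be multiplication by $|h|$ on $\ell^2G$. Then $[N,x]$ is bounded and $\|[N,e^{itx}]\|\le|t|\,\|[N,x]\|$. For small $t>0$, the unitary $w=e^{itx}$ generates $W^*(x)$ and satisfies the hypotheses.
\end{proof}

\noindent{\bf Remarks.} Suppose that $Dz_A=Cz_A$. For amenable $Q\supseteq A$ we then have $z_Q=cz_A$ for a projection $c\in C$, and $\varphi_Q|_M=\tau$ forces $c=1$. So $\widehat A$ is the unique maximal amenable extension of $A$.

A counterexample to Conjecture~\ref{conj} must therefore have three features. The intersection $A=Q_1\cap Q_2$ satisfies $Dz_A\neq Cz_A$, which is the analogue of having two ends. One of the $Q_i$ has a II$_1$ factor summand, by Theorem~\ref{centers}. And $A$ contains no unitary as in Theorem~\ref{smooth}. What remains to be shown is that an amenable algebra fixing one end of $A$ also fixes the other. For equivalence relations this follows from a mass transport argument \cite{Bo18}. We do not know a noncommutative substitute beyond the counting argument used for Theorem~\ref{smooth}.

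\end{document}
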